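# Tilting modules and decomposition numbers have intermediate growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $n$ and a prime $p>n$. We prove that the dimension of an indecomposable tilting module for $\mathrm{GL}_n$ in characteristic $p$ is at most quasi-polynomial in its highest weight. For $\mathrm{GL}_3$ we prove a matching lower bound along the walls of the dominant chamber. In particular, for $p\ge5$ the largest three-row decomposition number of the symmetric group $S_d$ is $\exp(\Theta(\log^2d))$. This rules out the exponential growth predicted by the original billiards conjecture of Lusztig and Williamson, and it also rules out polynomial growth.

## 1. Introduction

Let $G=\mathrm{GL}_n$ over an algebraically closed field $\Bbbk$ of characteristic $p$. Let $T(\lambda)$ be the indecomposable tilting module of highest weight $\lambda$, and put $\operatorname{sp}\lambda=\max_i\lambda_i-\min_i\lambda_i$. How fast does $\dim T(\lambda)$ grow when $n$ and $p$ are fixed?

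By Donkin and Erdmann [Do, Er],
$$(T(\lambda):\nabla(\mu))=[S^\mu:D^\lambda]\tag{1.1}$$
for partitions with at most $n$ rows and $\lambda$ $p$-regular. So this is also the question of how fast decomposition numbers of symmetric groups grow when the number of rows is bounded.

**Previous results.**

- Tensor products of exterior powers give $\dim T(\lambda)\le C^{\operatorname{sp}\lambda}$.
- For $n=2$, Donkin's tensor product formula [Do] gives a polynomial bound; see [COT]. For $n\ge3$ that formula does not reach the infinitely many weights near the walls. For $n=3$ the characters there have been determined only in bounded ranges [Pa, LW, Je].
- The characters are given by $p$-Kazhdan–Lusztig polynomials [AMRW, RW], but this description has not determined their growth.
- Lusztig and Williamson [LW] made a conjecture for $n=3$ which implies exponential growth. Jensen [Je] showed by computation that it needs a correction, and observed that the corrected conjecture no longer implies exponential growth. Outside a bounded range, both versions concern only the "second generation" approximation from below, so neither gives an upper bound.

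To my knowledge, neither a subexponential upper bound nor a superpolynomial lower bound was known for any fixed $n\ge3$ and $p$. We prove both.

**Theorem A.** Let $p>n$. There is a constant $C=C(n,p)$ such that for all dominant $\lambda$,
$$\log\dim T(\lambda)\le C\,\big(\log(\operatorname{sp}\lambda+2)\big)^{\lfloor n/2\rfloor+1}.$$
The same bound holds for the total dimension of the minimal complex of tilting modules representing the simple module $L(\lambda)$.

**Theorem B.** Let $n=3$ and $p\ge5$. There is $c>0$ such that
$$\log\dim T(\lambda)\ge c\,(\log\operatorname{sp}\lambda)^2$$
whenever $\min(\lambda_1-\lambda_2,\lambda_2-\lambda_3)<p-1$ and $\operatorname{sp}\lambda$ is large. So the exponent in Theorem A is sharp for $n=3$.

**Corollary C.** Let $p>n\ge3$. Let $D_n(d)$ be the largest number $[S^\mu:D^\lambda]$ for partitions $\lambda,\mu$ of $d$ with at most $n$ rows. For large $d$,
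$$c\,(\log d)^2\le\log D_n(d)\le C\,(\log d)^{\lfloor n/2\rfloor+1}.$$
The lower bound already holds for the multiplicity of the trivial module in some Specht module with at most three rows.

The corollary follows from (1.1), because the number of relevant $\mu$ and the dimensions of the $\nabla(\mu)$ are polynomial in $d$. We do not treat $p\le n$ or other root systems, and we do not know the best exponent for $n\ge4$.

**Method.** One step echoes an idea of Achar and Sobaje [AS]. They show that decomposing $\mathrm{St}\otimes T$, where $\mathrm{St}$ is the Steinberg module, corresponds to Smith–Treumann localization of a spherical parity sheaf. This replaces a tilting module $T$ by objects on a scale $p$ times smaller. One component of the localization is Frobenius contraction [LL].

We use the same decomposition algebraically, in a recursion on scales. Proposition 6.1 bounds the decomposition of $\mathrm{St}\otimes T$, and Frobenius contraction ends the recursion. The proof of that bound takes place on the Springer resolution and uses the theorems of Achar–Riche and Achar–Hardesty. It imitates the way in which the stalk of an indecomposable parity sheaf [JMW] is controlled by the cohomology of a link.

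**Conventions.** Assume $p>n\ge2$. The letter $C$ denotes constants that depend only on $n$ and $p$ and may change from line to line. Parameters satisfy $a\ge1$ and $r\ge2$. Functors between derived categories are derived.

We write $A\mid B$ if $A$ is a direct summand of $B$. An object is *built from* $X_1,\dots,X_a$ if it is an iterated extension of these objects, each used once. A simple module is *$r$-small* if its weights have sup norm at most $r$. Its dimension is then at most $r^C$.

## 2. Minimal complexes

Let $\mathcal T$ be a full additive Krull–Schmidt subcategory, with finite-dimensional Hom spaces, of a triangulated category $\mathcal D$. It is *silting* if $\mathrm{Hom}(\mathcal T,\mathcal T[i])=0$ for $i>0$ and its thick closure is $\mathcal D$. It is then the heart of a bounded weight structure. We recall standard facts from [Bo, §§3, 4, 6, 8.1]; see also [So].

Every $X\in\mathcal D$ has a *minimal weight complex* $w^\bullet(X)$. This is a bounded complex in $\mathcal T$ with radical differentials, unique up to isomorphism, and $X$ is built from the objects $w^i(X)[-i]$. Put
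$$|X|=\bigoplus_iw^i(X).$$
Write $X\le b$ if $w^i(X)=0$ for $i>b$, and $X\ge b$ if $w^i(X)=0$ for $i<b$.

**(W1)** A morphism $f:X\to X'$ induces a map of weight complexes whose cone is homotopy equivalent to $w^\bullet(\operatorname{cone}f)$. If $X\le0$ and $X'\ge0$, this map is the composite $w^0(X)\to X\to X'\to w^0(X')$. In general, if $X$ is built from objects $X_t$, then $w^i(X)\mid\bigoplus_tw^i(X_t)$, with equality for direct sums.

**(W2)** We have $X\le b$ if and only if $\mathrm{Hom}(\mathcal T,X[i])=0$ for $i>b$. We have $X\ge b$ if and only if $\mathrm{Hom}(X,\mathcal T[i])=0$ for $i>-b$. If $X\ge0$, every map from $X$ to an object of $\mathcal T$ factors through $X\to w^0(X)$.

**(W3)** If a triangulated functor $\Theta$ preserves the silting subcategories, then $w^i(\Theta X)\mid\Theta w^i(X)$. Equality holds if $\Theta$ preserves radical morphisms in $\mathcal T$, for example if it is full on $\mathcal T$.

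**(W4)** The Verdier quotient by the thick closure of a set of objects of $\mathcal T$ is full on $\mathcal T$, and the image of $\mathcal T$ is silting.

For a connected reductive group, tilting modules form a silting subcategory of $D^b\mathrm{Rep}$. They are closed under tensor products, so $|X\otimes X'|$ is a summand of $|X|\otimes|X'|$.

**Lemma 2.1.** The module $|L(\lambda)|$ has $T(\lambda)$ as a summand, and its weights lie in the convex hull of the Weyl group orbit of $\lambda$. Moreover $w^i(L(\lambda))=0$ for $|i|>\langle\lambda+\rho,2\rho^\vee\rangle/p$.

*Proof.* The module $L(\lambda)$ is represented by a complex of sums of $T(\mu)$ with $\mu\le\lambda$, and $T(\lambda)$ must occur. In the stated range, the groups $\mathrm{Ext}^{|i|}(\Delta(\mu),L(\lambda))$ and $\mathrm{Ext}^{|i|}(L(\lambda),\nabla(\mu))$ vanish for all $\mu$ by [Ja, II.6.20]. Apply (W2). ∎

## 3. The Springer resolution

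### Notation

Let $\hat G=G\times\mathbb G_m$ act on $\mathfrak g=\mathfrak{gl}_n$, with $z\in\mathbb G_m$ acting by $z^{-2}$. We call $\mathbb G_m$-weights *degrees*. The twist $\langle1\rangle$ raises degrees by one, and $\{1\}=\langle1\rangle[1]$.

Let $\pi:Y\to\mathcal N\subset\mathfrak g$ be the Springer resolution. Number the nilpotent orbits $\Omega_1,\dots,\Omega_N=\{0\}$ by weakly decreasing dimension. Put $U_0=\mathfrak g\setminus\mathcal N$ and $U_k=U_{k-1}\cup\Omega_k$. Then $U_k$ is open in $\mathfrak g$ and $\Omega_k$ is closed in $U_k$. For $U=U_k$ put
$$D(U)=D^b\mathrm{Coh}^{\hat G}(U),\qquad \mathcal C(U)=D^b\mathrm{Coh}^{\hat G}(\pi^{-1}U),\qquad\mathcal C=\mathcal C(\mathfrak g).$$
Restriction to a smaller open set is a Verdier quotient.

For $A\in D(U)$ and $X,X'\in\mathcal C(U)$, write $A^\vee$ for the dual of $A$, and put
$$AX=\pi^*A\otimes X,\qquad H(X,X')=\pi_*\mathcal Hom(X,X')\in D(U).$$
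Thus $\mathrm{Hom}(AX,X')=\mathrm{Hom}(A,H(X,X'))$.

For each orbit $\Omega$ fix $e\in\Omega$ in Jordan form, with $m_i$ blocks of size $i$. Let $\varphi$ be the usual cocharacter with $\mathrm{Ad}\,\varphi(z)e=z^2e$. The stabilizer of $e$ is $\hat G_e=L\ltimes R$, where
$$L=Z\times\mathbb G_m,\qquad Z=\prod_i\mathrm{GL}_{m_i},$$
and $\mathbb G_m$ is embedded by $z\mapsto(\varphi(z),z)$. The group $R$ is unipotent, and $\Bbbk[R]$ has degrees $\le0$.

An $L$-module $W$ defines a vector bundle on $\Omega$, which we regard as a sheaf $W_\Omega$ on $U$. In $D^b\mathrm{Rep}\,L$ we use the silting subcategory of sums of objects $T\{m\}$, with $T$ a tilting $Z$-module.

### Results that we quote

Let $\mathrm{Rep}_0G$ be the extended principal block, and identify $G$ with its Frobenius twist.

**(F1)** [AR, Theorems 1.1–1.3] There is a triangulated functor $F:\mathcal C\to D^b\mathrm{Rep}_0G$ with $F\mathcal O_Y=\Bbbk$ and $F\circ\{1\}\cong F$. There are natural isomorphisms
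$$\bigoplus_m\mathrm{Hom}(X,X'\{m\})\cong\mathrm{Hom}(FX,FX'),\qquad F(X\otimes V)\cong FX\otimes V^{(1)}.$$
Every tilting module in $\mathrm{Rep}_0G$ lies in the image of $F$.

Let $\mathcal T$ be the category of $E\in\mathcal C$ for which $FE$ is a tilting module.

**(F2)** [BR; MR; AR, §§9–10] The extended affine braid group acts on $\mathcal C$, and the action includes tensoring with every line bundle $\mathcal O_Y(\lambda)$. For $\mathrm{GL}_n$ it is generated by functors $J_s$, for finite simple reflections $s$, and $J_\omega$, for elements $\omega$ of length zero. Each $J_\omega$ permutes the standard and the costandard exotic sheaves. The functor $F$ sends these to the Weyl and dual Weyl modules.

For each $s$ there is a functor $\Xi_s$, written $\Pi^s\Pi_s$ in [AR], which $F$ intertwines with a wall-crossing functor. It is self-adjoint up to a power of $\{1\}$. The objects $J_s^{\pm1}X$ are built from shifts and twists of $X$ and $\Xi_sX$. All these functors are composites of Fourier–Mukai transforms relative to $\mathcal N$.

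**(F3)** [AH1, AH2] The category $D^b\mathrm{Coh}^{\hat G}(\mathcal N)$ has a silting subcategory $\mathcal S$ that contains $\pi_*\mathcal T$. Its indecomposable objects are the $\mathcal S(\Omega,T)\{m\}$, where $T$ is an indecomposable tilting module for the group $Z$ of $\Omega$. The object $\mathcal S(\Omega,T)$ is supported on $\overline\Omega$. Away from $\overline\Omega\setminus\Omega$ it equals $T_\Omega$, up to a power of $\{1\}$.

We note two consequences of (F1). First, for $E\in\mathcal T$ the algebra $\mathrm{End}(FE)$ is finite-dimensional and graded, with degree-zero part $\mathrm{End}(E)$. So $F$ preserves radical morphisms in $\mathcal T$ [GG].

Second, letting $V$ exhaust $\Bbbk[G]$ gives an isomorphism of total vector spaces
$$H^*(\mathfrak g,H(X,X'))\cong\mathrm{Ext}^*_{G_1}(FX,FX').\tag{3.1}$$
By [FP], it follows that $E\in\mathcal T$ is supported over $0$ if and only if $FE$ is projective over the Frobenius kernel $G_1$.

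We also use a consequence of the graded Nakayama lemma.

**(N)** Let $\Gamma$ act linearly on a vector space, which $\mathbb G_m$ scales. Every $(\Gamma\times\mathbb G_m)$-equivariant bounded coherent complex on that space is built from objects $A\otimes\mathcal O[i]$, with $A\in\mathrm{Rep}(\Gamma\times\mathbb G_m)$.

In particular, line bundles generate $\mathcal C$.

### Localizing $\mathcal T$

**Lemma 3.1.** The subcategory $\mathcal T$ is silting, and $\pi_*\mathcal Hom(E,E')\in\mathcal S$ for all $E,E'\in\mathcal T$.

*Proof.* Let $\mathcal T'$ consist of those $E\in\mathcal T$ for which the last assertion holds for every $E'$. It contains $\mathcal O_Y$ by (F3). It is closed under sums, summands and $\{\pm1\}$.

Let $\Phi$ be $\Xi_s$ or $J_\omega$, with right adjoint $\Phi'$. Both preserve $\mathcal T$ by (F2). For $J_\omega$ we use here that tilting modules are characterized by Ext-vanishing against Weyl and dual Weyl modules. On bounded above complexes, $\Phi$ commutes with tensoring by pullbacks from $\mathcal N$. Yoneda's lemma therefore gives
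$$\pi_*\mathcal Hom(\Phi E,E')\cong\pi_*\mathcal Hom(E,\Phi'E')$$
on $\mathcal N$. So $\Phi$ preserves $\mathcal T'$.

The thick closure of $\mathcal T'$ is thus stable under twists and under the braid group. It contains all line bundles, so it equals $\mathcal C$. With (F1), this shows that $\mathcal T$ is silting. By (W1), every $E=w^0(E)$ in $\mathcal T$ lies in $\mathcal T'$. ∎

Until the end of Section 5, fix $U=U_k$, $U'=U_{k-1}$ and $\Omega=\Omega_k$. Let $\mathcal C_\Omega\subset\mathcal C(U)$ consist of the objects that vanish over $U'$. Let $\mathcal T_U$ be the image of $\mathcal T$ in $\mathcal C(U)$, and put $\mathcal P=\mathcal T_U\cap\mathcal C_\Omega$.

**Proposition 3.2.**

1. The functor $\mathcal T\to\mathcal T_U$ is full, and $\mathcal T_U$ is silting in $\mathcal C(U)$.
2. The subcategory $\mathcal P$ is silting in $\mathcal C_\Omega$.
3. For $P\in\mathcal P$ and $E\in\mathcal T_U$, the object $H(P,E)$ is a sum of objects $T_\Omega\{m\}$, with $T$ a tilting $Z$-module.

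*Proof.* By (F3) and induction on orbits, the complexes on $\mathcal N$ supported outside $U$ are generated by objects of $\mathcal S$. We have
$$\mathrm{Hom}_{\mathcal C(U)}(E,E'[i])=\mathrm{Hom}_{\mathcal N\cap U}(\mathcal O,\pi_*\mathcal Hom(E,E')[i]),$$
and $\mathcal O_{\mathcal N}=\pi_*\mathcal O_Y$ lies in $\mathcal S$. So (1) follows from Lemma 3.1 and (W4).

By (1) and (W3), restriction to $U'$ commutes with each $w^i$. So $X\in\mathcal C_\Omega$ implies $w^i(X)\in\mathcal P$, which gives (2). Part (3) follows from Lemma 3.1 and (F3), since $H(P,E)$ is supported on $\Omega$. ∎

### Slices

As a $Z$-module,
$$\mathfrak g=\bigoplus_{i,j}\mathrm{Hom}(\Bbbk^{m_i},\Bbbk^{m_j})\otimes\mathrm{Hom}(\Bbbk^i,\Bbbk^j),$$
and $\operatorname{ad}e$ acts on the second factors. Choosing graded complements in those factors gives an $L$-stable complement $\mathfrak s$ to $[\mathfrak g,e]$. The dual $\mathfrak s^*$ has degrees $\ge2$.

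The group $\mathbb G_m\subset L$ contracts $S=e+\mathfrak s$ to $e$. Hence $S\subset U$, the map $G\times S\to\mathfrak g$ is smooth, and $S$ meets $\Omega$ transversally in the single point $e$.

Put $Y_S=\pi^{-1}S$, and write $X_S$ for the restriction of $X$ to $D^b\mathrm{Coh}^L(Y_S)$. For $P\in\mathcal P$, base change gives
$$\Theta_P(X):=R\Gamma(S,H(P,X)|_S)=R\mathrm{Hom}_{Y_S}(P_S,X_S)\in D^b\mathrm{Rep}\,L.$$
If $H(P,E)=\bigoplus_t(T_t)_\Omega\{m_t\}$, then $\Theta_P(E)=\bigoplus_tT_t\{m_t\}$. So $\Theta_P$ preserves the silting subcategories.

**Lemma 3.3.** The summands of the objects $P_S\otimes T$, for $P\in\mathcal P$ and tilting $Z$-modules $T$, form a silting subcategory of their thick closure. For $X\in\mathcal C_\Omega$ we have $w^i(X)_S=w^i(X_S)$.

*Proof.* We have
$$\mathrm{Hom}(P_S\otimes T,P'_S\otimes T'[i])=H^i(L,T^*\otimes T'\otimes\Theta_P(P')),$$
and this vanishes for $i\ne0$. If $H(P,P')=\bigoplus_t(T_t)_\Omega\{m_t\}$, then $\mathrm{Hom}(P_S,P'_S)=\bigoplus_{m_t=0}T_t^Z$. Each of these invariants extends to an invariant section over $\Omega$, because $R$ acts trivially on $T_t$. So restriction is full on $\mathcal P$, and (W3) applies. ∎

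Put $\epsilon=4/p$. A composition factor of $\mathrm{Sym}^j\mathfrak s^*$ has degree at least $2j$. Its highest weight $\nu$ for $Z$ satisfies $\langle\nu,2\rho_Z^\vee\rangle\le(2n-2)j$. Since $2-(2n-2)/p\ge\epsilon$, Lemma 2.1 gives
$$\mathrm{Sym}^j\mathfrak s^*\ge\epsilon j-C,\qquad(\mathrm{Sym}^j\mathfrak s^*)^*\le C-\epsilon j\quad\text{in }D^b\mathrm{Rep}\,L.\tag{3.2}$$

Finally, let $I\subset\mathcal O_U$ be the ideal of $\Omega$, and put
$$A_j=I^j/I^{j+1},\qquad K_m=\mathcal O_U/I^m.$$
The sheaf $A_j$ is a vector bundle on $\Omega$ with fibre $\mathrm{Sym}^j\mathfrak s^*$. Its dual $A_j^\vee$ is a vector bundle on $\Omega$ with fibre $(\mathrm{Sym}^j\mathfrak s^*)^*\otimes\det\mathfrak s$, shifted by $[-\dim\mathfrak s]$. We use Deligne's formula, in both $D(U)$ and $\mathcal C(U)$:
$$\varinjlim_m\mathrm{Hom}(I^mX,X')=\mathrm{Hom}(X|_{U'},X'|_{U'}).\tag{3.3}$$

## 4. Building an object from its fibres

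A complex of $L$-modules has *size $\le(a,r)$* if its cohomology has total dimension at most $a$, vanishes outside $[-r,r]$, and has weights of norm at most $r$. Weights include degrees.

An object $M\in D(U)$ has size $\le(a,r)$ if its derived fibre at the chosen point of every nilpotent orbit in $U$ does. An object of $D(U)$ is *$r$-free* if it has the form $V\otimes\mathcal O_U\langle j\rangle[i]$, where $V$ is an $r$-small simple $G$-module and $|i|,|j|\le r$.

**Lemma 4.1.** If $W$ is an $r$-small simple $L$-module, then $W_\Omega$ is built from at most $r^C$ objects that are $Cr$-free.

*Proof.* Let $\Gamma\subset G$ be the parabolic subgroup stabilizing the flag $(\ker e\cap\operatorname{im}e^{i-1})_i$. The successive quotients of this flag are the spaces $\Bbbk^{m_i}$. So $\hat G_e\subset\Gamma\times\mathbb G_m$, and $W$ extends to a $(\Gamma\times\mathbb G_m)$-module $\widetilde W$ with weights of norm at most $Cr$.

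Let $\Sigma\subset\mathfrak g\times G/\Gamma$ be the closure of the graph of the map $\Omega\to G/\Gamma$. Over $U$ it is just the graph. Hence $W_\Omega$ is the direct image of $\mathcal O_\Sigma\otimes\widetilde W$, restricted to $U$.

Apply (N) to $\mathcal O_\Sigma$. It follows that $W_\Omega$ is built from objects $R\mathrm{Ind}_\Gamma^G(A\otimes\widetilde W)\otimes\mathcal O_U[i]$, for a fixed finite list of pairs $(A,i)$. A line bundle on the flag variety whose weight has norm at most $Cr$ has cohomology of dimension at most $r^C$. The weights of that cohomology have norm at most $Cr$ [Ja, II.6.13]. The lemma follows. ∎

The next proof is a quantitative form of the window argument of [HL].

**Lemma 4.2.** If $M\in D(U)$ has nilpotent support and size $\le(a,r)$, then $M$ is built from at most $ar^C$ objects that are $Cr$-free.

*Proof.* We use induction on $k$. For $k=0$ we have $M=0$.

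Let $\eta>0$ be the degree of $\det\mathfrak s^*$. The *degrees* of an object $B\in D(U)$ will mean the degrees in the cohomology of its fibre $B_e$. For a simple $L$-module $W$, the degrees of $W_\Omega$ lie in $[\deg W,\deg W+\eta]$.

We have $\mathrm{Hom}^*(B,W_\Omega)=\mathrm{Ext}^*_{\hat G_e}(B_e,W)$, and $\Bbbk[R]$ has degrees $\le0$. This gives the first of the following statements, and duality gives the second.

- $\mathrm{Hom}^*(B,W_\Omega)=0$ if all degrees of $B$ are $>\deg W$.
- $\mathrm{Hom}^*(W_\Omega,B)=0$ if all degrees of $B$ are $<\deg W+\eta$.

Suppose $B$ is built from shifts of sheaves $W_\Omega$. By the first statement, we can reorder the pieces to obtain a triangle $B_+\to B\to B_-$. Here $B_+$ is built from the pieces with $\deg W\ge0$, and $B_-$ from the others.

Let $\mathcal W\subset D(U)$ be the triangulated subcategory of objects with degrees in $[0,\eta)$. For $B,B'\in\mathcal W$, the second statement gives $\mathrm{Hom}^*(K_m\otimes B,B')=0$ for all $m$. By (3.3), restriction $\mathcal W\to D(U')$ is fully faithful.

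Now let $B$ be any object whose fibre $B_e$ has size $\le(a,r)$. Take $m=\lceil r\rceil$ and put
$$B_1=\operatorname{cone}\big(B\to(K_m\otimes B)_-\big)[-1].$$
This object is built from $I^m\otimes B$ and $(K_m\otimes B)_+$, so its degrees are $\ge0$. Its fibre has size $\le(ar^C,Cr)$.

Choose $m'\le Cr$ larger than all degrees of $B_1$, and put
$$B_2=\operatorname{cone}\big((K_{m'}^\vee\otimes B_1)_+\to B_1\big).$$
Its degrees are $\ge0$. It is also built from $(K_{m'}^\vee\otimes B_1)_-$ and $(I^{m'})^\vee\otimes B_1$, so its degrees are $<\eta$. Thus $B_2\in\mathcal W$, and $B_2|_{U'}\cong B|_{U'}$.

Each of $B$ and $B_2$ is built from the other together with at most $ar^C$ objects $W_\Omega[i]$, where $W$ is $Cr$-small and $|i|\le Cr$. Lemma 4.1 applies to these objects.

By induction, $M|_{U'}$ is built from the restrictions of at most $ar^C$ objects $B^{(t)}$ that are $Cr$-free. By full faithfulness, $M_2$ is built from the objects $B_2^{(t)}$. Apply the preceding paragraph to $M$ and to each $B^{(t)}$. ∎

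**Lemma 4.3.** There are finitely many objects $X_\alpha,X'_\alpha\in\mathcal C$ such that every $X\in\mathcal C(U)$ is a summand of an object built from the $H(X'_\alpha,X)\,X_\alpha$.

*Proof.* The diagonal $\Delta\subset Y\times Y$ is cut out in stages by regular sections of external tensor products of equivariant vector bundles. Where two flags agree up to step $j-1$, agreement at step $j$ is the vanishing of a section of $\mathcal Hom(F_j/F_{j-1},\Bbbk^n/F'_j)$. Where the flags agree entirely, we use the difference of the two covectors. The Koszul resolutions show that $\mathcal O_\Delta$ is built from finitely many objects $X_\alpha\boxtimes(X'_\alpha)^\vee$.

Let $\mathcal K$ be the Koszul complex of the map $(y,y')\mapsto\pi(y)-\pi(y')\in\mathfrak g$. This map vanishes on $\Delta$, so $\mathcal O_\Delta\mid\mathcal O_\Delta\otimes\mathcal K$. By base change, the integral transform with kernel $(X_\alpha\boxtimes(X'_\alpha)^\vee)\otimes\mathcal K$ is $X\mapsto H(X'_\alpha,X)X_\alpha$. ∎

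Fix such a list, with $\mathcal O_Y$ among the $X_\alpha$. We say that $X\in\mathcal C(U)$ has *size $\le(a,r)$* if every $H(X'_\alpha,X)$ does. An object $BX_\alpha$ with $B$ $r$-free is called *$r$-basic*. Lemmas 4.2 and 4.3 give the following.

**Corollary 4.4.** An object of $\mathcal C(U)$ of size $\le(a,r)$ is a summand of an object built from at most $ar^C$ objects that are $Cr$-basic.

## 5. Links

Put $P_\Omega=\bigoplus_\alpha|A_0X_\alpha|\in\mathcal P$. We say that $P\in\mathcal P$ is *$(a,r)$-dominated* if
$$P_S\ \Big|\ (P_\Omega)_S\otimes\bigoplus_t|V_t|\{m_t\}$$
for a list of at most $a$ simple $r$-small $Z$-modules $V_t$ and integers $|m_t|\le r$.

For $X\in\mathcal C(U)$ we have
$$\begin{aligned}(A_jX)_S&=(A_0X)_S\otimes\mathrm{Sym}^j\mathfrak s^*,\\(A_j^\vee X)_S&=(A_0X)_S\otimes(\mathrm{Sym}^j\mathfrak s^*)^*\otimes\det\mathfrak s\,[-\dim\mathfrak s].\end{aligned}\tag{5.1}$$
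By (3.2) and Lemma 3.3, there is a number $c(X)$ such that
$$A_jX\ge\epsilon j-c(X),\qquad A_j^\vee X\le c(X)-\epsilon j\quad\text{for all }j.\tag{5.2}$$
If $X$ is $r$-basic, Lemma 2.1 allows us to take $c(X)\le Cr$.

It follows that for all $P\in\mathcal P$,
$$\mathrm{Hom}(I^mX,P[i])=0=\mathrm{Hom}(P,(I^m)^\vee X[i])\quad\text{if }i>c(X)-\epsilon m.\tag{5.3}$$
Indeed, by (5.2) and (W2), the transition maps in both direct systems are injective from $m$ onwards. The limits vanish by (3.3).

Define
$$\Lambda_m=\operatorname{cone}(K_m^\vee\to K_m),$$
where the map is the composite through $\mathcal O_U$. Replacing $m$ by $m+1$ changes $K_m$ and $\Lambda_m$ by bounded shifts of $A_m$ and $A_m^\vee$. By (5.2) and (W1), the objects $w^i(K_mX)$ and $w^i(\Lambda_mX)$ are independent of $m$ once $\epsilon m>|i|+c(X)+3$. Denote their stable values by $\kappa^i(X)$ and $\ell^i(X)$, respectively.

**Lemma 5.1.**

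1. If $X$ is $r$-basic and $|i|\le r$, then $\kappa^i(X)$ and $\ell^i(X)$ are $(r^C,Cr)$-dominated.
2. If $X|_{U'}$ is a summand of an object built from objects $X_t|_{U'}$, then $\ell^i(X)\mid\bigoplus_t\ell^i(X_t)$.
3. Let $E\in\mathcal T_U$ have no nonzero summand in $\mathcal P$. Then $K_mE\ge0$ for $m\gg0$, and $\kappa^i(E)=\ell^i(E)$ for $i\ge0$.

*Proof.* (1) We may take $m\le Cr$. By (5.1), the objects $(K_mX)_S$ and $(\Lambda_mX)_S$ are built from at most $r^C$ shifts of objects $(A_0X_\alpha)_S\otimes W$, with $W$ a $Cr$-small simple $L$-module. Apply Lemma 3.3 and (W1).

(2) Suppose $X\in\mathcal C_\Omega$. Then (5.3) and (W2), applied in $\mathcal C_\Omega$, give $I^mX\ge\epsilon m-c(X)$ and $(I^m)^\vee X\le c(X)-\epsilon m$. Since $\Lambda_m$ is built from $(I^m)^\vee$ and $I^m[1]$, we get $\ell^i(X)=0$ for all $i$.

By (W1), for arbitrary $X$ the object $\ell^i(X)$ therefore depends only on the image of $X$ in $\mathcal C(U)/\mathcal C_\Omega=\mathcal C(U')$. Objects and triangles of this quotient lift to $\mathcal C(U)$ up to isomorphism. So (W1) proves (2).

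(3) For $P\in\mathcal P$ and $i>0$ we have $\mathrm{Hom}(E,P[i])=0=\mathrm{Hom}(P,E[i])$. Together with (5.3), this gives $K_mE\ge0$ and $K_m^\vee E\le0$ for $m\gg0$.

By (W1), a weight complex of $\Lambda_mE$ is obtained by joining the minimal complexes of these two objects along the map
$$w^0(K_m^\vee E)\to E\to w^0(K_mE).$$
Its source and target lie in $\mathcal P$, and $E$ has no summand in $\mathcal P$. So this map is radical, and the joined complex is minimal. ∎

Now let $V$ be an $r$-small simple $G$-module, and put $X=\mathcal O_Y\otimes V\in\mathcal C$. By (F1), (W2) and Lemma 2.1 applied to $V^{(1)}$, we have $w^i(X)=0$ for $|i|>Cr$. Write
$$w^i(X)|_U=E^i\oplus P^i,$$
where $P^i\in\mathcal P$ and $E^i$ has no nonzero summand in $\mathcal P$. Put $E=\bigoplus_i E^i$, $P=\bigoplus_i P^i$ and $J=\kappa^0(E)$. Let $s_Z(r)$ be the maximum of $\dim|W|$ over the $r$-small simple $Z$-modules $W$.

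**Proposition 5.2.** Suppose that the restriction of $|X|$ to $U'$ has size $\le(a,r)$. Then:

1. $J\oplus P$ is $(ar^C,Cr)$-dominated;
2. the restriction of $|X|$ to $U$ has size $\le(ar^Cs_Z(Cr),Cr)$.

*Proof.* (1) Over $U'$ the objects $E$ and $|X|$ agree. Apply Corollary 4.4 on $U'$, and then Lemma 5.1. This shows that $\kappa^i(E)$ is $(ar^C,Cr)$-dominated whenever $|i|$ is at most a fixed multiple of $r$. In particular this holds for $J$.

For $P$, work on $U$ and take $m\gg0$. We have $w^i(X)\mid w^i(K_mX)\oplus w^i(I^mX)$. The object $I^mX$ is built from the $I^mP^j[-j]$ and the $I^mE^j[-j]$. As in the proof of Lemma 5.1(2), the former contribute nothing to $w^i$ for large $m$. Each $I^mE^j$ is built from $K_mE^j[-1]$ and $E^j$. Keeping only the summands in $\mathcal P$, we get
$$P^i\ \Big|\ \kappa^i(X)\oplus\bigoplus_j\kappa^{i-j-1}(E^j).$$
Summing over $|i|\le Cr$ proves (1).

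(2) Only the fibres at $e$ remain to be bounded. We have
$$H(X'_\alpha,E\oplus P)_e=R\Gamma\big(S,H(A_0^\vee X'_\alpha,E\oplus P)|_S\big).$$
The objects $A_0^\vee X'_\alpha$ are built from shifts of a fixed finite list of objects $P'\in\mathcal P$. So it suffices to bound the size of $\Theta(E\oplus P)$, where $\Theta=\Theta_{P'}$ for one such $P'$.

By Proposition 3.2(3), $H(P',E)$ is a sum of shifts of $\mathcal O_\Omega$-modules. It is therefore a summand of $K_m\otimes H(P',E)$, and so $\Theta(E)\mid\Theta(K_mE)$. Taking $w^0$ and using (W3) gives $\Theta(E)\mid\Theta(J)$. Hence, by (1),
$$\Theta(E\oplus P)\ \Big|\ \Theta(P_\Omega)\otimes\bigoplus_t|V_t|\{m_t\},$$
with at most $ar^C$ terms, each $V_t$ being $Cr$-small and $|m_t|\le Cr$. This has the required size. ∎

## 6. Proof of Theorem A

We prove by induction on $n$ that
$$\log s_{\mathrm{GL}_n}(r)\le C(\log r)^{\lfloor n/2\rfloor+1}.\tag{6.1}$$
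This implies Theorem A, by Lemma 2.1 and a twist by the determinant. For $n=1$ we have $s_{\mathrm{GL}_1}=1$.

For a nonzero orbit, every factor $\mathrm{GL}_{m_i}$ of $Z$ has $m_i\le\max(1,n-2)$. By induction $s_Z(r)\le Q(r)$, where $Q$ denotes a function of the form
$$Q(r)=\exp\big(C(\log r)^{\lfloor n/2\rfloor}\big).$$
Let $\mathrm{St}=L((p-1)\varsigma)$, where $\varsigma=(n-1,\dots,1,0)$.

**Proposition 6.1.** There is a fixed finite-dimensional $G$-module $B$ with the following properties, for every $r$-small simple $G$-module $V$.

1. There is a list of at most $Q(r)$ simple $Cr$-small modules $V_t$ such that
$$\mathrm{St}\otimes|V|\ \Big|\ B\otimes\bigoplus_t|V_t|^{(1)}.$$
2. For any finite-dimensional $G$-module $M$, the trivial module occurs at most $Q(r)\dim M$ times as a direct summand of $M\otimes|V|$.

*Proof.* By Steinberg's tensor product theorem, $V=V'\otimes(V'')^{(1)}$, where $V'$ belongs to a fixed finite set and $V''$ is simple and $Cr$-small. Put $X=\mathcal O_Y\otimes V''$. Then
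$$|V|\ \Big|\ |V'|\otimes F|X|.\tag{6.2}$$

Apply Proposition 5.2(2) successively to $\Omega_1,\dots,\Omega_{N-1}$, starting from $\mathcal C(U_0)=0$. This shows that $|X|$ has size $\le(Q(r),Cr)$ on $\mathfrak g\setminus\{0\}$.

Now take $\Omega=\{0\}$, so that $S=\mathfrak g$ and $Z=G$. Write $|X|=E\oplus P$ as in Section 5. By Proposition 5.2(1) and (F1),
$$F(J\oplus P)\ \Big|\ F(P_\Omega)\otimes\bigoplus_t|V_t|^{(1)},\tag{6.3}$$
with at most $Q(r)$ simple $Cr$-small modules $V_t$.

Let $u$ be the composite $E\to K_mE\to J$, for $m\gg0$. By (5.3) and (W2), every map from $E$ to an object of $\mathcal P$ factors through $u$. By (F1) and (3.1), every map from $FE$ to a $G_1$-projective tilting module factors through $Fu$.

This applies to the coevaluation $FE\to\mathrm{St}^*\otimes\mathrm{St}\otimes FE$. After tensoring with $\mathrm{St}$, the coevaluation is split injective. Therefore
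$$\mathrm{St}\otimes FE\ \Big|\ \mathrm{St}\otimes FJ.$$
With (6.2) and (6.3), this proves (1), for $B=\mathrm{St}\otimes F(P_\Omega)\otimes\bigoplus_{V'}|V'|$.

For (2), note that each indecomposable summand of $E$ is nonzero over $\mathfrak g\setminus\{0\}$. By Lemma 4.3 it contributes to one of the fibres that define size. So $E$ has at most $Q(r)$ indecomposable summands. The same holds for $FE$, since a finite-dimensional graded algebra with local degree-zero part is local [GG].

A tensor product of two indecomposable modules has at most one trivial summand, since radical morphisms lie in the kernel of the trace pairing. A tensor product with the $G_1$-projective module $FP$ has none. Now (2) follows from (6.2). ∎

To prove (6.1), let $V$ be simple and $r$-small, and let $k$ be minimal with $p^k>2r$. Put
$$\mathrm{St}_k=\bigotimes_{i<k}\mathrm{St}^{(i)},\qquad B_k=\bigotimes_{i<k}B^{(i)}.$$
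Applying Proposition 6.1(1) $k$ times gives
$$\mathrm{St}_k\otimes|V|\ \Big|\ B_k\otimes\bigoplus_t|V_t|^{(k)}.\tag{6.4}$$
Here the $V_t$ are $r'$-small, with $r'=C^kr$, and there are at most $Q(r')^k$ of them.

Let $\Phi(M)=\mathrm{Hom}_{G_k}(\mathrm{St}_k,M)^{(-k)}$, where $G_k$ is the $k$-th Frobenius kernel. Then $\dim\Phi(M)\le\dim M$ and $\Phi(M\otimes M'^{(k)})=\Phi(M)\otimes M'$. The module $\Phi(\mathrm{St}_k\otimes M)$ has the character of the Frobenius contraction,
$$\sum_\nu\dim M_{p^k\nu}\,e^\nu.$$
To see this, filter $\mathrm{St}_k\otimes M$ by baby Verma modules and use that $\mathrm{St}_k$ is simple and projective over $G_k$.

Let $\mu$ be a dominant weight of $|V|$, and put $M=L(\mu)^*\otimes|V|$. The weights of $M$ have norm at most $2r<p^k$. So $\Phi(\mathrm{St}_k\otimes M)$ is a trivial module, of dimension $\dim M_0\ge\dim|V|_\mu$. By (6.4) it is a summand of
$$\Phi(L(\mu)^*\otimes B_k)\otimes\bigoplus_t|V_t|.$$
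Proposition 6.1(2) therefore gives
$$\dim|V|_\mu\le r^C(\dim B)^k\,Q(r')^{k+1}.$$
Both $k$ and $\log r'$ are at most $C\log r$, and $|V|$ has at most $r^C$ distinct weights. This proves (6.1) and Theorem A. ∎

## 7. Proof of Theorem B

Let $n=3$ and $p\ge5$. The condition $\min(\lambda_1-\lambda_2,\lambda_2-\lambda_3)<p-1$ says exactly that $T(\lambda)$ is not $G_1$-projective [Ja, II.E.8]. Put
$$\psi(r)=\min\{\dim T(\lambda):\operatorname{sp}\lambda\ge r,\ T(\lambda)\text{ not }G_1\text{-projective}\}.$$
We will find $0<\delta<1$ such that
$$\psi(r)\ge\delta r\,\psi(\delta r)\quad\text{for large }r.\tag{7.1}$$
Iterate (7.1) $\lfloor\log r/(2\log\delta^{-1})\rfloor$ times. Each step contributes a factor of at least $\sqrt r$, so Theorem B follows.

### A computation on the flag variety

Let $\mathcal R(a,b)$ be the cohomology complex of the line bundle of weight $a\varpi_1+b\varpi_2$ on the flag variety of $\mathrm{SL}_3$.

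**Lemma 7.1.** Let $d=a-b$ and $j=a+b$. Suppose that $2\le j\le d/(6p)-1$ and $a\not\equiv-1\pmod p$. Then $\dim w^{2-j}(\mathcal R(a,b))\ge\psi(d/4)$.

*Proof.* Let $\sigma$ be the tensor functor on $D^b\mathrm{Rep}\,\mathrm{SL}_2=K^b(\mathrm{Tilt}\,\mathrm{SL}_2)$ induced by semisimplification to the Verlinde category. Write $S^i$ and $\Gamma^i$ for the symmetric and divided powers of the natural $\mathrm{SL}_2$-module.

The functor $\sigma$ kills $S^{pq-1}=S^{p-1}\otimes(S^{q-1})^{(1)}$. The sequence
$$0\to S^{i-1}\to S^i\otimes S^1\to S^{i+1}\to0$$
splits unless $p\mid i+1$. By induction,
$$\sigma(S^{pq+s})\cong\sigma(S^s)\otimes\sigma(S^{p-2})^{\otimes q}[q]\qquad(0\le s<p).$$
Thus $\sigma(S^i)$ is concentrated in cohomological degree $-\lfloor i/p\rfloor$. Dually, $\sigma(\Gamma^i)$ is concentrated in cohomological degree $\lfloor i/p\rfloor$. Both are nonzero unless $i\equiv-1\pmod p$.

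Put $V=\Bbbk^3$ and $h=-b-3=a-j-3\ge0$. The flag variety is a divisor of bidegree $(1,1)$ in $\mathbb P^2\times\mathbb P^2$. This gives a triangle
$$S^{a-1}V\otimes\Gamma^{h+1}V\longrightarrow S^aV\otimes\Gamma^hV\longrightarrow\mathcal R(a,b)[2].$$
Put $l=p(\lfloor a/p\rfloor-j)$. The hypotheses give $0\le l\le h$ and $l+j+2\le h+1$.

Restrict the triangle to $\mathrm{SL}_2$, and take the part on which $\operatorname{diag}(z,z,z^{-2})$ acts by $z^y$, where $y=a+3l-2h$. The first two terms become
$$D\oplus(S^{l+j+2}\otimes\Gamma^{h+1})\qquad\text{and}\qquad D\oplus(S^a\otimes\Gamma^l).$$
Here $D$ is the sum of the $S^i\otimes\Gamma^{i'}$ with $i+i'=a+l$, $i<a$ and $i'\le h$.

Now $\sigma(S^a\otimes\Gamma^l)$ is nonzero and lies in cohomological degree $-j$. On the other hand, $\sigma(S^{l+j+2}\otimes\Gamma^{h+1})$ has no cohomology in negative degrees. Comparing lengths, we see that $\sigma$ of the cone has nonzero cohomology in degree $-j$.

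So $w^{2-j}(\mathcal R(a,b))$ has an indecomposable summand $T(\mu)$ whose $z^y$-part is not killed by $\sigma$. This summand is not $G_1$-projective. Moreover
$$2\operatorname{sp}\mu\ge y\ge3l-a\ge2a-3p(j+1)\ge d/2.$$
Hence $\dim T(\mu)\ge\psi(d/4)$. ∎

### Proof of (7.1)

Let $r$ be large. Let $T(\lambda)$ be a tilting module that is not $G_1$-projective, with $\operatorname{sp}\lambda\ge r$.

**Step 1: passing to $\mathcal T$.** Translate $T(\lambda)$ to the principal block and back. By characters, the result is a sum of copies of $T(\lambda)$. Up to determinant twists, these translation functors use a fixed finite set of modules. So there is an indecomposable $E\in\mathcal T$, not supported over $0$, such that
$$FE=T(\lambda'),\qquad\operatorname{sp}\lambda'\ge r-C,\qquad\dim FE\le C\dim T(\lambda).$$

**Step 2: a line bundle on the minimal orbit.** Let $U=U_k$ be the first open set over which $E$ is nonzero, and let $\Omega=\Omega_k$. Then $E|_U\in\mathcal P$. The orbit $\Omega$ is regular or minimal, and $Z$ is a torus.

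By Lemma 4.3, $E|_U$ is a summand of an object built from shifts and twists of objects $\chi_\Omega X_\alpha$, with $\chi$ a character of $Z$. By (W1), for some $\chi$, $\alpha$ and $m$,
$$E|_U\ \Big|\ |\chi_\Omega X_\alpha|\{m\}.\tag{7.2}$$

If $\Omega$ is regular, then $Z$ is the centre of $G$, and we put $d=0$. If $\Omega$ is minimal, take $e$ to be the matrix unit in position $(1,3)$. Then $Z=\{\operatorname{diag}(x,y,x)\}$. Write $\chi=x^{\chi_1}y^{\chi_2}$ and put $d=\chi_1-2\chi_2$. In both cases, a determinant twist of $\chi$ has norm at most $|d|+2$.

By Lemma 4.1 and Proposition 3.2(1), $E$ is a summand of some $|X_\alpha\otimes V|\{m'\}$, where the weights of $V$ have $\operatorname{sp}\le C(|d|+1)$. Since $F$ preserves radical morphisms, $FE$ is a summand of $|FX_\alpha\otimes V^{(1)}|$. Lemma 2.1 now gives
$$r-C\le\operatorname{sp}\lambda'\le C(|d|+1).\tag{7.3}$$
As $r$ is large, $\Omega$ is the minimal orbit and $U=\mathfrak g\setminus\{0\}$.

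Restricting (7.2) to the slice gives $E_S\mid(P_\Omega)_S\otimes\chi\{m\}$. So $\mathrm{Hom}(\chi\{m\},\Theta_{P_\Omega}(E))\ne0$. Fix a lift $\widetilde P\in\mathcal T$ of $P_\Omega$, and put $M=H(\widetilde P,E)\in D(\mathfrak g)$. By Proposition 3.2(3),
$$\chi_\Omega\{m\}\ \Big|\ M|_U.\tag{7.4}$$

**Step 3: bounding the link by $\dim FE$.** In this step $A_i$, $K_q$ and $\Lambda_q$ refer to the zero orbit. The fibre of $M$ at $0$ is
$$M_0=R\Gamma(\mathfrak g,H(A_0^\vee\widetilde P,E)).$$
The fixed object $A_0^\vee\widetilde P$ is built from shifts of objects $P'\in\mathcal T$ supported over $0$. For each of these, $\Theta_{P'}(E)$ lies in the silting subcategory. By (3.1) its dimension is $\dim\mathrm{Hom}_{G_1}(FP',FE)\le C\dim FE$. Hence $\dim|M_0|\le C\dim FE$, and $w^i(M_0)=0$ for $|i|>C$.

The complex $R\Gamma(\mathfrak g,\Lambda_q\otimes M)$ is built from the objects
$$M_0\otimes\mathrm{Sym}^i\mathfrak g^*,\qquad M_0\otimes(\mathrm{Sym}^i\mathfrak g^*)^*\otimes\det\mathfrak g\,[-8]\qquad(i<q).$$
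By (3.2), only those with $i\le C$ contribute to $w^2$. So $w^2$ of this complex has dimension at most $C\dim FE$, uniformly in $q$.

In any fixed degree, and for $q\gg0$, the object $K_q\otimes M$ computes $R\Gamma(\mathfrak g,M)$. Likewise $K_q^\vee\otimes M$ computes the local cohomology of $M$ at $0$. So $\Lambda_q\otimes M$ computes $R\Gamma(U,M)$ in that degree.

For a complex of $\hat G$-modules, the part of degree $j$ contributes its $w^{2-j}$, taken as a complex of $G$-modules, to $w^2$. With (7.4), we obtain
$$\sum_j\dim w^{2-j}\big(R\Gamma(\Omega,\chi_\Omega)_j\big)\le C\dim FE,\tag{7.5}$$
where the subscript denotes the part of degree $j$.

**Step 4: computing the link.** Let $B^+$ be the group of upper triangular matrices. The stabilizer $\hat G_e$ is normal in $B^+\times\mathbb G_m$, with quotient $\mathbb G_m$. Inducing $\chi$ to $B^+\times\mathbb G_m$ gives the sum of all characters $(\mu,j)$ with
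$$\mu_1+\mu_3=\chi_1,\qquad\mu_2=\chi_2,\qquad\mu_1-\mu_3+j=0.$$
Inducing such a character further to $\hat G$ gives the cohomology of the line bundle of weight $(\mu_3,\mu_2,\mu_1)$, placed in degree $j$. So for $j\equiv d\pmod 2$, as complexes of $\mathrm{SL}_3$-modules,
$$R\Gamma(\Omega,\chi_\Omega)_j=\mathcal R\Big(\frac{j+d}2,\frac{j-d}2\Big).$$

The diagram automorphism exchanges $\mathcal R(a,b)$ and $\mathcal R(b,a)$, so in estimating (7.5) we may assume $d>0$. For large $d$, at least $d/(20p)$ values of $j$ satisfy the hypotheses of Lemma 7.1. Hence
$$\frac d{20p}\,\psi(d/4)\le C\dim FE\le C\dim T(\lambda).$$
Since $\psi$ is nondecreasing, this and (7.3) prove (7.1), and with it Theorem B. ∎
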